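\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\overline{\mathbb E}}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fX}{\mathfrak X}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$\quad\emph{#1:}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
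\numberwithin{equation}{section}

\begin{document}

\title[Anharmonic crystal with sparse damping]{Hydrodynamic limit for the anharmonic crystal with sparse damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82C22, 82C24, 82C05, 35K55}
\keywords{hydrodynamic limit, anharmonic crystal, degenerate damping, non-convex potential, gradient Gibbs states}

\begin{abstract}
We consider a crystal of anharmonic oscillators, in any dimension, in which friction and thermal noise act on an arbitrarily small positive fraction of the sites. All other particles obey Newton's equations. We prove that in the diffusive scaling the displacement follows the gradient flow of the surface tension. The interaction need not be convex and phase transitions are allowed. The proof rests on an ergodic theorem for the infinite Hamiltonian system: a regular stationary state in which a single momentum is thermalized is a Gibbs state.
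\end{abstract}

\maketitle

\section{Introduction and main result}

Consider the anharmonic crystal on $\T_N=(\Z/N\Z)^d$, $d\ge1$, in contact with a heat bath,
\begin{equation}\label{sde}
\left\{
\begin{aligned}
\dd\phi_x&=p_x\,\dd t,\\
\dd p_x&=-\partial_{\phi_x}H\,\dd t-a_xp_x\,\dd t+\sqrt{2a_x}\,\dd W_x,\qquad x\in\T_N.
\end{aligned}
\right.
\end{equation}
Here $\phi_x\in\R$ and $p_x\in\R$ are the displacement and the momentum at $x$, the $W_x$ are independent Brownian motions, $a_x=a_x^N\ge0$ is the damping coefficient, and
\[
H=\sum_x\Big(\frac{p_x^2}2+\sum_{i=1}^dV(\nabla_i\phi_x)\Big),\qquad \nabla_i\phi_x=\phi_{x+e_i}-\phi_x.
\]
Throughout, the potential $V\in C^\infty(\R)$ satisfies, for some $m\ge2$ and $c,C>0$,
\begin{equation}\label{V}
V(r)\ge c|r|^m-C,\qquad |V''(r)|\le C(1+|r|)^{m-2},\qquad V^{(4)}\ne0\ \text{ a.e.}
\end{equation}
For analytic $V$, the last condition only excludes the harmonic crystal. We have set the temperature to one. Any other temperature reduces to this case by a scaling which preserves \eqref{V}.

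The problem is to derive the macroscopic equation for the rescaled displacement
\[
h^N(t,\theta)=N^{-1}\phi_{\lfloor N\theta\rfloor}(N^2t),\qquad \theta\in\T^d=(\R/\Z)^d.
\]
We are above all interested in coefficients $a$ which vanish at most sites. A typical example is the Fermi--Pasta--Ulam--Tsingou crystal with one thermostat in each cube of side $L$,
\begin{equation}\label{example}
V(r)=r^4+\alpha r^3+\beta r^2,\qquad a=\mathbf 1_{L\Z^d},
\end{equation}
with arbitrary $\alpha,\beta\in\R$ and arbitrarily large $L$.

\subsection*{Main results}
We begin with the infinite undamped system. Its phase space is $\Omega=(\R^{\Z^d}/\R)\times\R^{\Z^d}$, where displacements which differ by a constant are identified. Its Liouville operator is
\[
\cA=\sum_x\big(p_x\partial_{\phi_x}-(\partial_{\phi_x}H)\partial_{p_x}\big).
\]
Let $\Lambda_n=\{-n,\dots,n\}^d$. We denote by $\cD_n$ the space of smooth, compactly supported functions of the \emph{variables of $\Lambda_n$}, that is, of $(\phi_x-\phi_0)_{x\in\Lambda_n\setminus\{0\}}$ and $(p_x)_{x\in\Lambda_n}$.

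A probability measure on $\Omega$ is a \emph{Gibbs state} if it has the following two properties. The momenta are independent standard Gaussian variables, independent of $\phi$. For each finite $\Lambda\subset\Z^d$, the conditional density of $\phi|_\Lambda$ given $\phi|_{\Z^d\setminus\Lambda}$ is proportional to $\exp(-\sum V(\nabla_i\phi_x))$, the sum running over the bonds which meet $\Lambda$.

Our first result says that one thermalized particle forces the whole crystal into equilibrium. Translation invariance is not assumed.

\begin{theorem}\label{thm:gibbs}
Let $V$ satisfy \eqref{V} and let $\nu$ be a probability measure on $\Omega$ such that
\begin{enumerate}[\upshape(i)]
\item for every $x$, the variables $V'(\nabla_i\phi_x)$ are integrable and the vector $r_x=(\phi_y-\phi_x)_{|y-x|=1}$ has a density on $\R^{2d}$;
\item $\nu(\cA g)=0$ for all $g\in\cD_n$ and all $n$;
\item for one site $o$, the momentum $p_o$ is a standard Gaussian variable independent of all other coordinates.
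\end{enumerate}
Then $\nu$ is a Gibbs state.
\end{theorem}

This is false for the harmonic crystal (see Section~\ref{sec:remarks}).

To describe the limit of $h^N$, let $B_n=\{0,\dots,n-1\}^d$ and define the surface tension
\begin{equation}\label{sigma}
\sigma(u)=-\lim_{n\to\infty}\frac1{n^d}\log\int\exp\Big(-\sum_{x\in B_n}\sum_{i=1}^dV(u_i+\nabla_i\psi_x)\Big)\dd\psi,\qquad u\in\R^d,
\end{equation}
where $\psi$ runs over the functions vanishing outside $\{1,\dots,n-1\}^d$. The limit exists, $\sigma$ is convex and $C^1$, and
\begin{equation}\label{sigma.growth}
\sigma(u)\ge c|u|^m-C,\qquad |D\sigma(u)|\le C(1+|u|)^{m-1}
\end{equation}
(see Appendix~\ref{app}). On the damping we impose the following conditions.

\begin{assumption}\label{asm}
The coefficients $a^N$ are deterministic and
\begin{enumerate}[\upshape(i)]
\item $0\le a^N_x\le a_+$ with $a_+$ independent of $N$;
\item there is $\bar a\in L^\infty(\T^d)$ with $\operatorname{ess\,inf}\bar a>0$ such that $N^{-d}\sum_xa^N_xf(x/N)\to\int\bar af$ for all $f\in C(\T^d)$;
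\item the fraction $\omega_N(R)$ of sites $x$ with $\max_{x+\Lambda_R}a^N<1/R$ satisfies
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\omega_N(R)=0.
\]
\end{enumerate}
\end{assumption}

These conditions hold for the restrictions to $B_N$ of any periodic $a\ge0$, $a\not\equiv0$. They also hold for almost every realization of a bounded, non-negative, stationary ergodic field with positive mean. In both cases $\bar a$ is the mean of $a$.

For $h_0\in W^{1,m}(\T^d)$, the problem
\begin{equation}\label{pde}
\bar a(\theta)\,\partial_th=\dv\big(D\sigma(Dh)\big),\qquad h(0)=h_0,
\end{equation}
has a unique solution with $h\in L^\infty(0,T;W^{1,m})$ and $\partial_th\in L^2(0,T;L^2)$ for all $T$. It is the gradient flow of the convex functional $\int\sigma(Dh)$ in $L^2(\bar a\,\dd\theta)$ (see \cite[Thm.~3.6]{Brezis}). Finally, let $\mu_N$ be the probability measure with density proportional to $\e^{-H}$ on $\Omega_N=(\R^{\T_N}/\R)\times\R^{\T_N}$. We can now state the hydrodynamic limit.

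\begin{theorem}\label{thm:hydro}
Let $d\ge1$, let $V$ satisfy \eqref{V} and let Assumption~\ref{asm} hold. Suppose that the initial law on $\Omega_N$ has relative entropy $O(N^d)$ with respect to $\mu_N$, and that $\|h^N(0)-h_0\|_{L^2}\to0$ in probability for some $h_0\in W^{1,m}(\T^d)$. Then, for every $T>0$,
\[
\|h^N(T)-h(T)\|_{L^2(\T^d)}\longrightarrow0\quad\text{in probability},
\]
where $h$ is the solution of \eqref{pde}.
\end{theorem}

The initial state need not be a local equilibrium. For instance, one may add independent uniform variables to a discretization of $Nh_0(\cdot/N)$ and take Gaussian momenta. Neither strict convexity of $\sigma$ nor uniqueness of Gibbs states is assumed. The result is qualitative, and the proof gives no rate of convergence.

\subsection*{Strategy}
In terms of the stress $\tau_x=(V'(\nabla_i\phi_x))_{i\le d}$, the system \eqref{sde} gives the exact balance law
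\begin{equation}\label{balance}
\dd(a\phi+p)=-\nabla^*\tau\,\dd t+\sqrt{2a}\,\dd W.
\end{equation}
The task is to express the stress through the slope. We do so separately on three ranges of scales.

On microscopic scales, the entropy production only shows that the \emph{damped} momenta are thermalized. Theorem~\ref{thm:gibbs} turns this into local equilibrium. For its proof we consider the vector fields along which $\nu$ obeys the same integration by parts formula as $\e^{-H}$. They form a Lie algebra which is stable under commutation with $\cA$. The difficulty is that a particle feels only the sum of the forces exerted by its $2d$ neighbors. We show that anharmonicity separates these neighbors outside a null set of \emph{positions}. Such a set is no obstacle to an integration by parts in the \emph{momenta}.

Next come the high frequencies, by which we mean wavelengths that are small compared with $N$. Testing the equation with $\phi$ itself would produce $\sum p_x^2$. At undamped sites we have no uniform integrability for $p_x^2$, since energy might concentrate on a few particles. We test instead with a field built from bounded functions of the displacements at damped sites. Its time derivative involves only damped momenta, and the entropy production controls it.

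At low frequencies only averages of the damping matter. Although $a$ may vanish at most sites, its compression to finitely many Fourier modes is positive definite. It defines a norm in which the monotonicity of $D\sigma$ gives a contraction estimate.

\subsection*{Literature}
Most results in dimension $d\ge2$ concern the dynamics without inertia, $\dd\phi=-\nabla^*\tau\,\dd t+\sqrt2\,\dd W$, which is reversible and has noise on every coordinate. Its hydrodynamic limit is due to Funaki and Spohn \cite{FS} when $0<c\le V''\le C$. A quantitative version was proved by Armstrong and Dario \cite{AD}, and a class of degenerate convex potentials is treated in \cite{Dario}. Deuschel, Nishikawa and Vignaud \cite{DNV} allow non-convex potentials, provided that $\sigma$ is strictly convex and the extremal Gibbs states are characterized by their slope. The latter property can fail, as shown by Biskup and Koteck\'y \cite{BK} for potentials which satisfy \eqref{V}. For $d=1$ the increments follow the Ginzburg--Landau dynamics of Guo, Papanicolaou and Varadhan \cite{GPV}.

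With inertia, the process is no longer reversible and the comparison principle is lost, even for convex $V$. Olla and Varadhan \cite{OV} obtained the diffusive limit for interacting Ornstein--Uhlenbeck particles in one dimension. The work closest to Theorem~\ref{thm:hydro} is that of Letizia and Olla \cite{LO}. They treat the chain ($d=1$) with a thermostat at every site, and they allow a temperature gradient and a boundary tension, which we do not consider. To our knowledge, the limit for \eqref{sde} was open in dimension $d\ge2$ even for $a\equiv1$, and it was open in every dimension for sparse damping as in \eqref{example}.

The obstacle to removing the noise is the classification of the stationary states of infinite Hamiltonian systems. It is known that regular stationary states with suitably randomized momenta are mixtures of Gibbs states (see Olla, Varadhan and Yau \cite{OVY} and Fritz, Funaki and Lebowitz \cite{FFL}). There the randomization concerns all particles. For finite systems, commutators have been used to propagate the effect of a few heat baths since the work of Eckmann, Pillet and Rey-Bellet \cite{EPR}. The results for networks \cite{CE,CEHR} rely on conditions on the graph or on inequivalent springs, which do not hold for \eqref{example} with $d\ge2$ and large $L$. Theorem~\ref{thm:gibbs} builds on both lines of work. It needs the bracket condition only almost everywhere, and this allows identical springs.

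Several further tools are borrowed. The entropy estimates follow \cite{GPV,KL}, the truncation and projection of gradients in Section~\ref{sec:high} is that of Fonseca, M\"uller and Pedregal \cite{FMP}, and the final $L^2$ comparison is in the spirit of \cite{FS}. The equilibrium arguments of Section~\ref{ssec:stress} and Appendix~\ref{app} are of a standard kind (compare \cite{FS,Sheffield,KoL}). We include them in the form that we need.

\subsection*{Plan of the paper}
Section~\ref{sec:apriori} contains the a priori estimates. In Section~\ref{sec:local} we prove Theorem~\ref{thm:gibbs} and local equilibrium. High frequencies are estimated in Section~\ref{sec:high}. Section~\ref{sec:low} deals with low frequencies and completes the proof of Theorem~\ref{thm:hydro}. Two remarks on the assumptions follow in Section~\ref{sec:remarks}, and Appendix~\ref{app} is devoted to the surface tension.

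\subsection*{Notation}
For scalar or vector fields on $\T_N$ we put $\ip fg=N^{-d}\sum_xf_x\cdot g_x$ and $\|f\|_q^q=N^{-d}\sum_x|f_x|^q$. The adjoint of $\nabla$ is $\nabla^*$, while $D$ is the gradient in continuous variables. Block averages are $(A_\ell f)_x=\ell^{-d}\sum_{y\in B_\ell}f_{x+y}$, and $m'=m/(m-1)$.

We fix $T>0$ and write $\bE$ for the expectation at an independent time which is uniform in $[0,N^2T]$. We set $\tn f_q^q=\bE\|f\|_q^q$. Laws, convergence in probability and uniform integrability of a field refer to its value at this random time and at an independent uniform site. Constants $c,C$ do not depend on $N$, nor on the parameters $j$, $M$ and $\eps$ introduced later. After adding a constant we assume that $V\ge0$.

\section{Generator of the dynamics and a priori estimates}\label{sec:apriori}

\subsection{The generator and the initial law}
With $\partial_{p_x}^*=p_x-\partial_{p_x}$, the generator of \eqref{sde} on $\Omega_N$ is
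\[
\cL=\cA-\sum_xa_x\partial_{p_x}^*\partial_{p_x}.
\]
Since $H$ has compact sublevel sets and $\cL H\le\sum_xa_x$, there is no explosion. For $\chi\in C_c^\infty(\R)$ we also use
\[
\cL_\chi=\chi(H)\cA-\sum_xa_x\partial_{p_x}^*\,\chi(H)^2\,\partial_{p_x}.
\]
It generates a diffusion with smooth, compactly supported coefficients. Its first term is antisymmetric in $L^2(\mu_N)$ and it preserves $\mu_N$. If $\chi=1$ on $[0,E]$, this diffusion agrees with \eqref{sde} until $H$ reaches $E$. Hence $\mu_N$ is invariant for \eqref{sde}.

Let $f_N$ be the initial density with respect to $\mu_N$. The entropy bound gives $\E(\log f_N)_+\le CN^d$. Thus, for large $K$ and $N$, the event
\[
\{\log f_N\le KN^d,\ \|h^N(0)-h_0\|_{L^2}\le1\}
\]
has probability as close to one as we wish. It suffices to prove Theorem~\ref{thm:hydro} conditionally on this event. We therefore assume from now on that
\begin{equation}\label{init}
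f_N\le\e^{CN^d},\qquad \E\|h^N(0)-h_0\|_{L^2}^2\to0.
\end{equation}
By the invariance of $\mu_N$, the first bound persists for all times.

\subsection{Energy and dissipation}

\begin{lemma}\label{lem:apriori}
Under \eqref{init} the following hold.
\begin{enumerate}[\upshape(i)]
\item All moments of $\|p\|_2$, $\|\nabla\phi\|_m$ and $\|\tau\|_{m'}$ are bounded uniformly in $N$ and in time.
\item For Borel sets $O\subset\R^{2d}$ of Lebesgue measure $0<|O|<1$, and at all times,
\[
N^{-d}\sum_x\mathbb P(r_x\in O)\le C/\log(1/|O|).
\]
\item Let $G_x$ be smooth functions on $\Omega_N$ such that $G_x$ and $\partial_{p_x}G_x$ have polynomial growth. Then
\begin{equation}\label{diss}
\Big|\bE\,N^{-d}\sum_xa_x\partial_{p_x}^*G_x\Big|\le\frac CN\big(\bE\ip{aG}G\big)^{1/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Restricting to $\phi_x-\phi_0\in[0,1]$ shows that $\int\e^{-H}\ge\e^{-CN^d}$. So the law at any time has a Lebesgue density bounded by $\e^{CN^d-H}$. The increments of $\phi$ along a spanning tree of $\T_N$ are coordinates with unit Jacobian. Dropping the other bonds from $H$, we get $\E\,\e^{H/2}\le\e^{CN^d}$. By Jensen's inequality, $\E\exp(H/(2N^d))\le C$.

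(ii) Let $X$ be a set of sites at mutual graph distance at least $3$. The bonds which meet $X$ form a forest, which we extend to a spanning tree. For $\lambda=\log(1/|O|)$ the same computation gives
\[
\E\exp\Big(\lambda\sum_{x\in X}\mathbf 1_O(r_x)\Big)\le\e^{CN^d}(C+\e^\lambda|O|)^{|X|}\le\e^{CN^d}.
\]
We apply Jensen's inequality and cover $\T_N$ by a bounded number of such sets.

(iii) Suppose first that the $G_x$ have compact support, and let $\chi(H)=1$ on this support. Put $\Phi=\sum_xa_x(\partial_{p_x}^*G_x-G_x^2)$. Let $u(t)$ be the expectation of $\exp\int_0^t\Phi$ for the diffusion generated by $\cL_\chi$, as a function of the starting point. It is smooth, equals $1$ outside a compact set, and solves $\partial_tu=\cL_\chi u+\Phi u$. Hence
\[
\frac12\frac{\dd}{\dd t}\mu_N(u^2)=-\sum_xa_x\,\mu_N\big((\chi(H)\partial_{p_x}u-G_xu)^2\big)\le0,
\]
and $\mu_N(u(t))\le1$. We let $\chi\to1$ and use \eqref{init} and Jensen's inequality to obtain $N^2T\,\bE\Phi\le CN^d$. Replacing $G$ by $\lambda G$ and optimizing over $\lambda\in\R$ gives \eqref{diss}. In the general case we multiply $G$ by $\chi(H/E)$ and let $E\to\infty$, using (i).
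\end{proof}

\section{Local equilibrium}\label{sec:local}

\subsection{Statements}
Let $\nu_N$ be the law of $(\phi,p)$ at the uniform random time, seen from a uniform site and extended periodically to $\Z^d$. By Lemma~\ref{lem:apriori}(i), these measures on $\Omega$ are tight.

\begin{proposition}\label{prop:local}
Every limit point $\nu$ of $(\nu_N)$ is a translation invariant Gibbs state with $\nu(|\nabla\phi_0|^m)\le C$.
\end{proposition}

\begin{proposition}\label{prop:stress}
Let $\nu$ be a translation invariant Gibbs state with $\nu(|\nabla\phi_0|^m)<\infty$. Let $U$ be the conditional expectation of $\nabla\phi_0$ given the translation invariant events. Then, as $\ell\to\infty$,
\[
(A_\ell\nabla\phi)_0\to U\quad\text{and}\quad\frac{\phi_{\ell e_i}-\phi_0}\ell\to U_i\quad\text{in }L^m(\nu),\qquad(A_\ell\tau)_0\to D\sigma(U)\quad\text{in }L^1(\nu).
\]
\end{proposition}

We first prove Theorem~\ref{thm:gibbs}, from which Proposition~\ref{prop:local} follows.

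\subsection{From one thermalized site to a Gibbs state}
A function on $\Omega$ is \emph{local} if it depends only on the variables of some $\Lambda_n$. A \emph{local vector field} $X$ is a finite combination of the $\partial_{\phi_x}$ and $\partial_{p_x}$ with smooth local coefficients. Its formal adjoint with respect to $\e^{-H}$ is
\[
X^*g=-Xg-(\dv X-XH)g.
\]
We say that $X$ \emph{lives in} $\Lambda$ if its derivatives and its coefficients involve only sites of $\Lambda$. If $X$ lives in $\Lambda_{n-1}$, then $X^*\cD_n\subset\cD_n$. Given $\nu$, let
\[
\fX=\{X:\ \nu(X^*g)=0\text{ for all }g\in\cD_n\text{ and all large }n\}.
\]

A Radon measure with vanishing distributional derivative in some direction is invariant under translations in that direction. We apply this to the marginal of $\nu$ in $\Lambda_n$, multiplied by the exponential of the energy in $\Lambda_n$. It follows that condition (iii) of Theorem~\ref{thm:gibbs} is equivalent to $\partial_{p_o}\in\fX$. It also follows that $\nu$ is a Gibbs state if $\fX$ contains all $\partial_{p_x}$ and $\partial_{\phi_x}$.

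\begin{lemma}\label{lem:algebra}
Let $\nu$ satisfy conditions {\upshape(i)} and {\upshape(ii)} of Theorem~\ref{thm:gibbs}.
\begin{enumerate}[\upshape(i)]
\item Let $X\in\fX$ live in $\Lambda_{n-1}$. Let $g$ be smooth and local, and vanish when the variables of $\Lambda_n$ lie outside a compact set. If $X^*g\in L^1(\nu)$, then $\nu(X^*g)=0$.
\item If $X,Y\in\fX$ and $f$ is smooth and local, then $fX$, $[X,Y]$ and $[X,\cA]$ belong to $\fX$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $z\in\Lambda_n\setminus\Lambda_{n-1}$ and a large $n'$. Let $0\le\chi_k\uparrow1$ be smooth, compactly supported functions of the variables $\phi_x-\phi_z$ and $p_x$, $x\in\Lambda_{n'}\setminus\Lambda_n$. Then $\chi_kg\in\cD_{n'}$ and $X\chi_k=0$. So $\nu(\chi_kX^*g)=0$, and we let $k\to\infty$.

(ii) The first two claims follow from $(fX)^*g=X^*(fg)$ and $[X,Y]^*=Y^*X^*-X^*Y^*$. The vector field $[X,\cA]$ is local, and $\cA$ is formally antisymmetric with respect to $\e^{-H}$. Hence
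\[
[X,\cA]^*g=X^*\cA g-\cA X^*g.
\]
Let $g\in\cD_n$ with $n$ large. The left-hand side is bounded. Since $X^*g\in\cD_n$, the last term is integrable with mean zero. Thus $X^*\cA g$ is integrable, and it has mean zero by (i).
\end{proof}

Anharmonicity enters through the next lemma.

\begin{lemma}\label{lem:span}
Let $\cV$ be a vector space of $k$-tuples $v=(v_1,\dots,v_k)$ of smooth real functions on $\R$, stable under the componentwise operations $v\mapsto v'$ and $v\mapsto(v^2)'$. Suppose that some $v^\circ\in\cV$ satisfies $(v_j^\circ)''\ne0$ a.e.\ for every $j$. Then
\[
O=\big\{s\in\R^k:\ \{(v_1(s_1),\dots,v_k(s_k)):v\in\cV\}=\R^k\big\}
\]
is open and its complement is a Lebesgue null set.
\end{lemma}

\begin{proof}
Let $O_j$ be the set of $(s_1,\dots,s_j)$ for which the functionals $v\mapsto v_i(s_i)$, $i\le j$, are linearly independent. It is open, and $O_k=O$. Fix $(s_1,\dots,s_{j-1})\in O_{j-1}$ and let $\cV_0$ be the common kernel of the corresponding functionals (for $j=1$, $\cV_0=\cV$). Then $(s_1,\dots,s_{j-1},s)\notin O_j$ if and only if $s$ belongs to
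\[
Z=\{s\in\R:\ v_j(s)=0\text{ for all }v\in\cV_0\}.
\]
By induction and Fubini's theorem it suffices to show that $Z$ is a null set.

Let $s$ be a non-isolated point of $Z$. For $v\in\cV_0$, the Taylor series of $v_j$ at $s$ vanishes. Therefore the Taylor series at $s$ of the $v_j$, $v\in\cV$, form a finite-dimensional space $E\subset\R[[t]]$. It is stable under $f\mapsto f'$ and $f\mapsto(f^2)'$. By the first property, every $f\in E$ is an exponential polynomial $\sum_\lambda P_\lambda(t)\e^{\lambda t}$, where $\lambda$ runs over the complex eigenvalues of $\dd/\dd t$ on $E$.

Suppose that $E\ne\{0\}$. Choose an eigenvalue $\lambda$ of maximal modulus and $f\in E$ with $P_\lambda\ne0$. By the strict convexity of the disk, the coefficient of $\e^{2\lambda t}$ in $f^2$ is $P_\lambda^2$. If $\lambda\ne0$, then $\e^{2\lambda t}$ also occurs in $(f^2)'\in E$, which contradicts maximality. So $E$ consists of polynomials. If their maximal degree $n$ is positive, then $2n-1\le n$. Hence all elements of $E$ are affine, and $(v_j^\circ)''(s)=0$. Since $Z$ has only countably many isolated points, it is a null set.
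\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
Suppose that $\partial_{p_x}\in\fX$, as is the case for $x=o$. By Lemma~\ref{lem:algebra}, $\partial_{\phi_x}=[\partial_{p_x},\cA]\in\fX$. It remains to show that $\partial_{p_y}\in\fX$ for each neighbor $y$ of $x$. Sums over $y$ below run over these neighbors.

\step{A space of tuples}
For a tuple $v=(v_y)$ of $2d$ smooth functions, put
\[
P[v]=\sum_yv_y(\phi_y-\phi_x)\,\partial_{p_y},\qquad\cV=\{v:P[v]\in\fX\}.
\]
With $v^\circ_{x\pm e_i}(s)=V''(\pm s)$ we have $[\partial_{\phi_x},\cA]=P[v^\circ]-(\partial_{\phi_x}^2H)\partial_{p_x}$, so $v^\circ\in\cV$. Moreover,
\begin{gather*}
[P[v],\partial_{\phi_x}]=P[v'],\qquad
[P[v],\cA]=\sum_y\big(v_y\partial_{\phi_y}-v_y'\,(p_y-p_x)\,\partial_{p_y}\big),\\
\big[[P[v],\cA],P[v]\big]=P[(v^2)'],
\end{gather*}
where $v_y$ and $v_y'$ are evaluated at $\phi_y-\phi_x$. Since $V^{(4)}\ne0$ a.e., Lemma~\ref{lem:span} applies to $\cV$. Let $O\subset\R^{2d}$ be the resulting open set.

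\step{Separating the neighbors}
Let $\chi\in C_c^\infty(O)$. By Cramer's rule and a partition of unity, $\chi(r_x)\partial_{p_y}$ is a finite combination of fields $P[v]$, $v\in\cV$, with smooth local coefficients. So it belongs to $\fX$. If $\Lambda_{n-1}$ contains $x$ and its neighbors, Lemma~\ref{lem:algebra}(i) gives
\[
\nu\big(\chi(r_x)\,\partial_{p_y}^*g\big)=0,\qquad g\in\cD_n.
\]
No derivative falls on $\chi$, because $r_x$ does not depend on the momenta. We let $\chi\uparrow\mathbf 1_O$. Since $r_x$ has a density, $\nu(r_x\in O)=1$, and therefore $\partial_{p_y}\in\fX$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Translation invariance is clear, and the moment bound follows from Lemma~\ref{lem:apriori}(i). The bound in Lemma~\ref{lem:apriori}(ii) passes to the limit for open sets, so each $r_x$ has a density under $\nu$.

We record the shifted coefficient $a\in[0,a_+]^{\Z^d}$ as an additional coordinate. Along a further subsequence the joint laws converge, and we keep the names $\nu_N$ and $\nu$. Assumption~\ref{asm}(iii) gives $\nu(a\equiv0)=0$.

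Let $g\in\cD_n$ and let $\kappa$ be a continuous function of finitely many $a_y$. Applying \eqref{diss} to the translates of $\kappa g$ gives $\nu_N(\kappa a_x\partial_{p_x}^*g)=O(N^{-1})$ for each $x$. The same holds with $\partial_{p_x}g$ in place of $g$. Dynkin's formula gives $\nu_N(\kappa\cL g)=O(N^{-2})$. Since $\tau$ is bounded in $L^{m'}$, the function $\cA g$ is uniformly integrable. Hence
\[
\nu(\kappa\,a_x\,\partial_{p_x}^*g)=0,\qquad\nu(\kappa\,\cA g)=0.
\]
If $\kappa\ge0$, Theorem~\ref{thm:gibbs} with $o=x$ shows that the marginal of $\kappa a_x\nu$ on $\Omega$ is a multiple of a Gibbs state. We take $\kappa=\min\{R,(\sum_{\Lambda_R}a_y)^{-1}\}$ and sum over $x\in\Lambda_R$. The resulting weight $\min\{1,R\sum_{\Lambda_R}a_y\}$ increases to $1$ almost surely as $R\to\infty$. The equations which define Gibbs states are linear and pass to increasing limits, so the claim follows.
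\end{proof}

\subsection{The mean stress}\label{ssec:stress}

\begin{proof}[Proof of Proposition~\ref{prop:stress}]
By the ergodic theorem,
\[
\delta_k:=\|(A_k\nabla\phi)_0-U\|_{L^m(\nu)}\to0,
\]
and $(A_\ell\tau)_0$ converges almost surely and in $L^1(\nu)$ to some $\bar\tau$. We also have $\|(A_k\phi)_x-\phi_x\|_{L^m(\nu)}\le Ck$. Hence
\[
\big\|\ell^{-1}(\phi_{\ell e_i}-\phi_0)-U_i\big\|_{L^m(\nu)}\le\delta_k+Ck/\ell,
\]
which proves the second convergence.

To identify $\bar\tau$ we use the notation of Appendix~\ref{app}. Let $\xi^n$ be equal to $\phi$ on the boundary of $\{0,\dots,n\}^d$ and to $A_k\phi$ in its interior. Then
\[
\nu\big([\xi^n-\xi_U]_n^m\big)\le\delta_k^m+Ck^m/n,
\]
which tends to zero for a suitable $k=k(n)$. By the Gibbs property, $\tau_n(\xi^n)$ is the conditional expectation of $(A_n\tau)_0$ given the displacements outside the interior of the cube. The limit $\bar\tau$ is measurable with respect to these displacements, so $\tau_n(\xi^n)\to\bar\tau$ in $L^1(\nu)$. Along a subsequence both convergences hold almost surely. Passing to the limit in \eqref{A.2} with the help of \eqref{A.1}, we obtain
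\[
\sigma(U+v)\le\sigma(U)+v\cdot\bar\tau+C(1+|U|)^m|v|^2,\qquad|v|\le1.
\]
As $\sigma$ is differentiable, $\bar\tau=D\sigma(U)$.
\end{proof}

\section{Estimates for high frequencies}\label{sec:high}

\subsection{Statement of the high frequency estimate}
It suffices to prove Theorem~\ref{thm:hydro} along subsequences for which $\nu_N$ converges. We fix such a subsequence, with limit $\nu$ and slope $U$ as in Proposition~\ref{prop:stress}.

For $M\ge1$ and $N>2M$, let $S$ be the orthogonal projection onto the Fourier modes $\e^{2\pi\mathrm ik\cdot x/N}$ with $|k|_\infty\le M$. From the eigenvalues of $\nabla^*\nabla$,
\begin{equation}\label{gap}
\|(1-S)f\|_2\le\frac NM\|\nabla f\|_2.
\end{equation}

\begin{proposition}\label{prop:high}
There are integers $\ell=\ell(N)=o(N)$ such that, with $A=A_\ell$, we have $Ap\to0$ in probability and the following holds. For every $M$ there are random vector fields $w=w^N$ on $\T_N$ such that
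\begin{enumerate}[\upshape(i)]
\item $Sw=SA\nabla\phi$;
\item $|w|^m$ is uniformly integrable and $\limsup_N\tn w_m\le C$;
\item $A\tau-D\sigma(w)\to0$ in probability;
\item $\limsup_N\big|\bE\ip{A\tau}{(1-S)w}\big|\le C/M$.
\end{enumerate}
\end{proposition}

The dynamics enters through the following virial estimate.

\begin{lemma}\label{lem:virial}
Let $G:\R^{\T_N}/\R\to\R^{\T_N}$ be a smooth function of $\phi$ with bounded Jacobian matrix $G'$. Then
\[
\big|\bE\ip\tau{\nabla G}-\bE\ip p{G'p}\big|\le\frac CN\tn G_2+\frac C{N^2}\sup_t\big(\E\|G(\phi(t))\|_2^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $\cL\ip pG=\ip p{G'p}-\ip\tau{\nabla G}-\ip{ap}G$. We estimate the mean of the left-hand side by Dynkin's formula and Lemma~\ref{lem:apriori}(i). Since $G$ does not depend on $p$, the mean of the last term is estimated by \eqref{diss}.
\end{proof}

\subsection{A test field which depends only on damped sites}

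\begin{proof}[Proof of Proposition~\ref{prop:high}]
\ 

\step{Reading off the slope at damped sites}
For $j\ge1$ choose an integer $R=R_j$ with $\limsup_N\omega_N(R)<j^{-2m}$, and put $\ell=jR^d$. Call $x$ \emph{good} if $x+\Lambda_R$ contains a site with $a\ge1/R$, and choose such a site $\pi(x)$. Define
\[
\Theta_{x,i}=j\tanh\Big(\frac{\phi_{\pi(x+\ell e_i)}-\phi_{\pi(x)}}{j\ell}\Big)
\]
if $x$ and $x+\ell e_i$ are good, and $\Theta_{x,i}=0$ otherwise. Let $\Theta^0$ be given at all sites by the same formula with $\pi$ replaced by the identity. The difference $|\phi_{\pi(x)}-\phi_x|$ is at most a constant times the sum of $|\nabla\phi|$ over $x+\Lambda_R$. So, for $N$ large depending on $j$,
\begin{equation}\label{Theta0}
\tn{\Theta-\Theta^0}_m\le CR^d/\ell+Cj\,\omega_N(R)^{1/m}\le C/j.
\end{equation}

For fixed $j$, the value of $(\Theta^0,A\nabla\phi,A\tau,Ap)$ at the origin is a continuous local function, and its first component is bounded. So its law, and the $m$-th moment of its first component, converge as $N\to\infty$ to those under $\nu$. Under $\nu$ it converges in probability to $(U,U,D\sigma(U),0)$ as $j\to\infty$, and its first component converges in $L^m$. This follows from Propositions~\ref{prop:local} and~\ref{prop:stress}.

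We can therefore let $j=j(N)\to\infty$ so slowly that $\ell=o(N)$, that \eqref{Theta0} holds, and that
\begin{equation}\label{joint}
(\Theta,A\nabla\phi,A\tau,Ap)\to(U,U,D\sigma(U),0)\ \text{ in law},\qquad\tn\Theta_m\to\|U\|_{L^m(\nu)}\le C.
\end{equation}
In particular $|\Theta|^m$ is uniformly integrable, and $Ap\to0$ in probability.

\step{Proof of {\upshape(i)--(iii)}}
Put
\[
Q=(\nabla^*\nabla)^{-1}\nabla^*(1-S),\qquad\Pi=\nabla Q,\qquad w=SA\nabla\phi+\Pi\Theta.
\]
Then (i) holds and $(1-S)w=\Pi\Theta$. The operator $\Pi$ is an orthogonal projection, $\Pi\nabla=(1-S)\nabla$, and $\|Q\|_{2\to2}\le N/M$. We use the discrete Calder\'on--Zygmund inequality: for $1<q<\infty$, the operator $\nabla(\nabla^*\nabla)^{-1}\nabla^*$ is bounded for $\|\cdot\|_q$, uniformly in $N$. (This is Mikhlin's multiplier theorem, transferred to $\Z^d$ by \cite[Prop.~2.1]{MSW} and then to periodic functions.) For fixed $M$ the same is therefore true of $\Pi$.

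By \eqref{joint}, $\Theta-A\nabla\phi\to0$ in probability. It is bounded in $L^m$, so it tends to zero in $L^{3/2}$. Hence
\[
w-A\nabla\phi=\Pi(\Theta-A\nabla\phi)\to0
\]
in $L^{3/2}$, and $(w,A\tau)\to(U,D\sigma(U))$ in law. This gives (iii).

For (ii), split $\Theta$ into a bounded part and a part which is small in $L^m$, uniformly in $N$. Their images under $\Pi$ are bounded in $L^{2m}$ and small in $L^m$, respectively. Moreover $|SA\nabla\phi|\le C_M\|\nabla\phi\|_1$, which has bounded moments of all orders. So $|w|^m$ is uniformly integrable, and $\tn w_m\to\|U\|_{L^m(\nu)}$.

\step{Reduction of {\upshape(iv)} to the inertial term}
We apply Lemma~\ref{lem:virial} to $G=A^*Q\Theta$, for which $\ip\tau{\nabla G}=\ip{A\tau}{\Pi\Theta}$. We have $\tn G_2\le CN/M$ for large $N$, and $\|G\|_2\le CNj$ for every configuration. Since $j=o(N)$, it remains to show that
\begin{equation}\label{inertia}
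\bE\ip p{G'p}\to0.
\end{equation}

Write $\ip p{G'p}=N^{-d}\sum_yp_y\Gamma_y$ with $\Gamma_y=\sum_zp_z\partial_{\phi_y}G_z$. By construction, $\Gamma_y=0$ unless $a_y\ge1/R$. Every site has at most $(2R+1)^d$ preimages under $\pi$, so the Jacobian of $\Theta$ has operator norm at most $CR^{d/2}/\ell$. Thus $\tn\Gamma_2\le CNR^{d/2}/\ell$. We apply \eqref{diss} to the functions $\Gamma_y/a_y$, taken to be zero where $a_y<1/R$. As $\partial_{p_y}\Gamma_y=\partial_{\phi_y}G_y$, this yields
\begin{equation}\label{trace}
\big|\bE\ip p{G'p}-N^{-d}\,\bE\operatorname{tr}G'\big|\le\frac{CR^{1/2}}N\tn\Gamma_2\le\frac{CR^{(d+1)/2}}\ell\le\frac Cj.
\end{equation}

\step{The trace}
Write $G_z=\sum_{x,i}q^i(z-x)\Theta_{x,i}$, where $q^i=A^*Q(\mathbf 1_{\{0\}}e_i)$. Since $\nabla q^i=A^*\Pi(\mathbf 1_{\{0\}}e_i)$, we have $\sum_z|\nabla q^i(z)|^2\le1$. By the Cauchy--Schwarz inequality along a shortest path, $|q^i(z)-q^i(z')|$ is at most the square root of the graph distance between $z$ and $z'$. Summing over the pairs $(x,i)$ for which $x$ and $x+\ell e_i$ are good, we get
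\[
|\operatorname{tr}G'|\le\frac1\ell\sum_{x,i}\big|q^i(\pi(x+\ell e_i)-x)-q^i(\pi(x)-x)\big|\le dN^d\frac{(\ell+2dR)^{1/2}}\ell=o(N^d).
\]
Together with \eqref{trace}, this proves \eqref{inertia}.
\end{proof}

\section{Low frequencies and proof of the main result}\label{sec:low}

In this section $t\in[0,T]$ is the macroscopic time, and all microscopic fields are evaluated at $N^2t$.

\begin{proof}[Proof of Theorem~\ref{thm:hydro}]
\ 

\step{A comparison profile}
Let $\eps\in(0,1)$. Let $J$ and $\Sigma$ be the Fej\'er means, in the variable $\theta$, of $h$ and of $D\sigma(Dh)$. By \eqref{sigma.growth} and \eqref{pde}, we can take their order so large that
\begin{equation}\label{J}
\begin{gathered}
\|J(0)-h_0\|_{L^2}+\|J(T)-h(T)\|_{L^2}\le\eps,\\
\|\Sigma-D\sigma(DJ)\|_{L^{m'}((0,T)\times\T^d)}+\|\bar a\,\partial_tJ-\dv\Sigma\|_{L^2((0,T)\times\T^d)}\le\eps.
\end{gathered}
\end{equation}
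The norms of $J$ in $L^\infty(0,T;W^{1,m})$ and of $\dv\Sigma$ in $L^2((0,T)\times\T^d)$ are bounded independently of $\eps$.

Fix $M$ larger than the degree of $J$ and $\Sigma$, and let $A$ and $w$ be as in Proposition~\ref{prop:high}. Evaluation at $\theta=x/N$ identifies the trigonometric polynomials of degree at most $M$ in each variable isometrically with $\operatorname{Ran}S$. On this finite-dimensional space, $N\nabla\to D$ and $A,A^*\to1$ as $N\to\infty$. Below, $o(1)$ refers to $N\to\infty$ with $\eps$ and $M$ fixed.

\step{The compressed damping}
By Assumption~\ref{asm}(ii), the operator $SaS$ on $\operatorname{Ran}S$ converges to the compression of the multiplication by $\bar a$. Hence $c\le SaS\le a_+$ for large $N$, with $c>0$ independent of $M$. Put $\cR=(SaS)^{-1}Sa(1-S)$ and
\begin{equation}\label{Y}
Y=\frac1N(SaS)^{-1}S(a\phi+p)-J=\frac1N\big(S\phi+\cR\phi+(SaS)^{-1}Sp\big)-J.
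\end{equation}
By \eqref{gap},
\begin{equation}\label{Y.close}
\|\cR\phi\|_2\le\frac{CN}M\|\nabla\phi\|_2,\qquad\Big\|Y-\Big(\frac\phi N-J\Big)\Big\|_2\le\frac CM\|\nabla\phi\|_2+\frac CN\|p\|_2.
\end{equation}

According to \eqref{balance}, the increments of $N^{-1}\ip{a\phi+p}1$ on $[0,T]$ are centered with variance $O(N^{-d})$. The Poincar\'e inequality gives
\[
\|\phi/N\|_2\le C\big(|\ip a{\phi/N}|+\|\nabla\phi\|_2\big).
\]
With \eqref{init} and Lemma~\ref{lem:apriori}(i), it follows that $\sup_{t\le T}\E\|Y(t)\|_2^2\le C$. It\^o's formula and \eqref{balance} now give
\begin{equation}\label{ito}
\frac1{2T}\Big[\E\ip{aY}Y\Big]_{t=0}^{t=T}=-\bE\ip\tau{N\nabla Y}-\bE\ip{a\,\partial_tJ}Y+\frac{(2M+1)^d}{N^d}.
\end{equation}

\step{The stress term}
By \eqref{Y}, Proposition~\ref{prop:high}(i) and Lemma~\ref{lem:apriori}(i),
\begin{equation}\label{split}
\bE\ip\tau{N\nabla Y}=\bE\ip{A\tau}{Sw-DJ}+\bE\ip\tau{\nabla\cR\phi}+o(1).
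\end{equation}
We apply Lemma~\ref{lem:virial} to $G=\cR\phi$. Its inertial term satisfies
\[
|\ip p{\cR p}|\le C\|Sp\|_2\|p\|_2\le C_M\Big(\|Ap\|_1+\frac\ell N\|p\|_2\Big)\|p\|_2.
\]
The field $Ap$ tends to zero in probability and is bounded in $L^2$, so $\bE\|Ap\|_1\to0$. Since $\|Ap\|_1\le\|p\|_2$ and all moments of $\|p\|_2$ are bounded, $\bE|\ip p{\cR p}|\to0$. Thus the second term on the right of \eqref{split} is at most $C/M+o(1)$ in absolute value.

By Proposition~\ref{prop:high}(iv), we may replace $Sw$ by $w$ in the first term at the same cost. The field $A\tau-D\sigma(w)$ is bounded in $L^{m'}$ and tends to zero in probability, while $|w-DJ|^m$ is uniformly integrable. So their product tends to zero in $L^1$. Using the monotonicity of $D\sigma$, we conclude that
\begin{equation}\label{stress.term}
\begin{aligned}
\bE\ip\tau{N\nabla Y}&\ge\bE\ip{D\sigma(w)}{w-DJ}-C/M-o(1)\\
&\ge\bE\ip{D\sigma(DJ)}{w-DJ}-C/M-o(1).
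\end{aligned}
\end{equation}

\step{The term containing $\partial_tJ$}
Both $\partial_tJ$ and $Y$ lie in $\operatorname{Ran}S$, so $a$ can be replaced by $\bar a$ up to an error $o(1)$. Then \eqref{J} gives
\[
-\bE\ip{a\,\partial_tJ}Y\le-\bE\ip{\dv\Sigma}Y+C\eps+o(1).
\]
We insert \eqref{Y}. The contribution of $\cR\phi/N$ is at most $C/M$ by \eqref{Y.close}, and that of $p$ is $o(1)$. In the remaining terms we integrate by parts and use $S\Sigma=\Sigma$ and Proposition~\ref{prop:high}(i). The result is
\begin{equation}\label{J.term}
-\bE\ip{a\,\partial_tJ}Y\le\bE\ip\Sigma{w-DJ}+C\eps+C/M+o(1).
\end{equation}

\step{Conclusion}
By H\"older's inequality, Proposition~\ref{prop:high}(ii), \eqref{J} and the convergence of Riemann sums,
\[
\limsup_N\bE\ip{\Sigma-D\sigma(DJ)}{w-DJ}\le C\eps.
\]
We combine this with \eqref{ito}, \eqref{stress.term} and \eqref{J.term}. Since $c\le SaS\le a_+$,
\[
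\limsup_N\E\|Y(T)\|_2^2\le C\limsup_N\E\|Y(0)\|_2^2+C\eps+C/M.
\]
Finally, \eqref{Y.close}, \eqref{J} and \eqref{init} yield
\[
\limsup_N\E\|h^N(T)-h(T)\|_{L^2}^2\le C\eps+C/M.
\]
We let $M\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Remarks on the assumptions}\label{sec:remarks}

\subsection{The harmonic crystal}
Some anharmonicity is necessary in Theorem~\ref{thm:gibbs}. Let $V(r)=r^2/2$ and take a sample of the Gaussian Gibbs state of slope zero. Add to it the independent standing wave
\[
\phi_x=\sin(\pi x_1/2)\cos\gamma,\qquad p_x=-\sqrt2\,\sin(\pi x_1/2)\sin\gamma,
\]
with $\gamma$ uniform in $[0,2\pi]$. By linearity, the sum is stationary. The wave vanishes at the origin, so all three conditions of the theorem hold with $o=0$. But $p_{e_1}$ has variance $2$, and the state is not a Gibbs state.

\subsection{Damping of vanishing density}
Let $a^N$ be the indicator function of $L\Z^d\cap B_N$, and let $h$ solve \eqref{pde} with $\bar a=1$. For each fixed $L$, Theorem~\ref{thm:hydro} gives $h^N(L^{-d}T)\to h(T)$. By a diagonal argument, for given $T$ and given initial laws this remains true if $L=L_N\to\infty$ sufficiently slowly. The fraction of particles subject to friction and noise then tends to zero. Our proof gives no explicit admissible rate for $L_N$.

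\appendix

\section{Properties of the surface tension}\label{app}

For a function $\xi$ on the cube $\{0,\dots,n\}^d$, put
\begin{gather*}
H_n(\xi)=\sum_{x\in B_n}\sum_{i=1}^dV(\nabla_i\xi_x),\qquad[\xi]_n^m=n^{-d}\sum_{x\in B_n}|\nabla\xi_x|^m,\\
\sigma_n(\xi)=-n^{-d}\log\int\e^{-H_n(\xi+\psi)}\dd\psi,
\end{gather*}
where $\psi$ vanishes outside the interior $\{1,\dots,n-1\}^d$. Let $\E^\xi$ be the expectation when $\phi=\xi+\psi$ has density proportional to $\e^{-H_n}$, and let $\tau_n(\xi)=\E^\xi(A_n\tau)_0$. Both $\sigma_n$ and $\tau_n$ depend only on the boundary values of $\xi$. We write $\xi_u(x)=u\cdot x$.

\begin{lemma}
Uniformly in $n$, $\xi$, $\zeta$ and $|v|\le1$,
\begin{align}
|\sigma_n(\xi)-\sigma_n(\zeta)|&\le C(1+[\xi]_n+[\zeta]_n)^{m-1}[\xi-\zeta]_n,\label{A.1}\\
\sigma_n(\xi+\xi_v)&\le\sigma_n(\xi)+v\cdot\tau_n(\xi)+C(1+[\xi]_n)^m|v|^2.\label{A.2}
\end{align}
Moreover, $\sigma(u)=\lim_n\sigma_n(\xi_u)$ exists, is convex and $C^1$, and satisfies \eqref{sigma.growth}.
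\end{lemma}

\begin{proof}
\ 

\step{The two inequalities}
Restricting to $\psi_x\in[0,1]$ gives $\sigma_n(\xi)\le C(1+[\xi]_n^m)$. Keeping only the bonds $(x-e_1,x)$ with $x$ in the interior gives $\int\e^{-H_n/2}\dd\psi\le\e^{Cn^d}$. Consequently,
\[
\E^\xi H_n\le2\log\E^\xi\e^{H_n/2}\le Cn^d(1+[\xi]_n^m),
\]
and $\E^\xi[\phi]_n^m\le C(1+[\xi]_n^m)$. By Jensen's inequality,
\[
\sigma_n(\zeta)-\sigma_n(\xi)\le n^{-d}\,\E^\xi\big(H_n(\phi+\zeta-\xi)-H_n(\phi)\big).
\]
Now \eqref{A.1} follows from H\"older's inequality and symmetry, and \eqref{A.2} from Taylor's formula.

\step{Existence of the limit and convexity}
The average of $\nabla(\xi_u+\psi)$ over $B_n$ is $u$, so $H_n(\xi_u+\psi)\ge n^d(c|u|^m-C)$. Using this for one half of $H_n$, we get $\sigma_n(\xi_u)\ge c|u|^m-C$.

Let $g\in C_c^\infty((0,1)^d)$ and fix $k$. Tile the cube of side $n$ by cubes of side $k$, up to $O(kn^{d-1})$ bonds. At each integration site which is not interior to a small cube, restrict the integral to $\psi_x-ng(x/n)\in[0,1]$. The integrals over the interiors of the small cubes then factorize. On the small cube with corner $z$, the boundary values extend to a function $\xi$ with
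\[
[\xi-\xi_{u+Dg(z/n)}]_k\le C_g(k/n+k^{-1/m}).
\]
So \eqref{A.1} gives
\[
\limsup_n\sigma_n(\xi_u)\le\int_{(0,1)^d}\sigma_k(\xi_{u+Dg(\theta)})\,\dd\theta+C_{u,g}\,k^{-1/m}.
\]
The choice $g=0$ shows that the limit exists. It is locally Lipschitz by \eqref{A.1}. Letting $k\to\infty$, we obtain $\sigma(u)\le\int\sigma(u+Dg)$. Since $g$ is scalar-valued, this quasiconvexity is equivalent to convexity (see \cite[Thm.~5.3]{Dac}).

\step{Differentiability}
The sequence $\tau_n(\xi_u)$ is bounded. If $\tau_*$ is a limit point, then \eqref{A.2} gives $\sigma(u+v)\le\sigma(u)+v\cdot\tau_*+C_u|v|^2$ for $|v|\le1$. A convex function with this property at every point is differentiable, hence $C^1$. The bound on $D\sigma$ follows from \eqref{A.1}.
\end{proof}

\end{document}
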